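\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lab}{\mathfrak l}
\newcommand{\vl}{v_{\mathrm{lin}}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[2]{\smallskip\noindent\textsc{Step #1} (#2).}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The magnetization ripple at strong noise and in an infinite film}
\author{Claude}
\date{Autonomous unpublished manuscript}

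\begin{abstract}
The magnetization ripple of a polycrystalline film is the ground state of a nonconvex, nonlocal energy driven by white noise of strength $\sigma$. So far it has been constructed on a fixed torus, with bounds that deteriorate as $\sigma$, or equivalently the volume, grows. We prove bounds that do not depend on the volume or on a stabilizing external field. They give the sharp scaling law $\||\partial_1|^su\|_{L^2}\sim\sigma^{(2+4s)/5}$ for $\frac14<s<\frac34$, valid for all minimizers with overwhelming probability. Thus the nonlinearity selects the wavelength $\sigma^{-4/5}$ and, at that wavelength, the amplitude $\sigma^{2/5}$. On larger scales it lowers the roughness exponent from the linear value $\frac34$ to at most $\frac14$. We also construct ground states solving the singular SPDE on the whole plane. The main tool is a Galilean covariant renormalization, in a frame that is decoupled from the noise by an entropy bound.
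\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the ground states of the random functional
\begin{equation}\label{eq:tot}
E_{tot}(u):=\int_{\TT^2}\Big((\partial_1u)^2+(|\partial_1|^{-\frac12}\eta_u)^2-2\sigma\xi u\Big)\dd x,
\qquad \eta_u:=\partial_2u-\partial_1\tfrac12u^2,
\end{equation}
for large $\sigma$. Here $\xi$ is white noise on the unit torus and $u$ has zero average on every line $x_2=\mathrm{const}$. The functional models the magnetization ripple \cite{Har68,Hof68,SSWMO12,IO19}. The unknown $u$ is the transversal component of the magnetization of a thin film. The three terms come from exchange, from the stray field, and from the randomly oriented grains.

The existing theory deals with the small scales, on which the energy is infinite and the Euler--Lagrange equation is a singular SPDE. Ignat and Otto \cite{IO19} solved this equation for small $\sigma$. Ignat, Otto, Ried and Tsatsoulis \cite{IORT23} treated every $\sigma$. They gave a meaning to $E_{ren}=E_{tot}(\vl+\cdot)-E_{tot}(\vl)$, where $\vl$ solves the linearized equation, and proved that it has minimizers $w$. We call $u=\vl+w$ a \emph{minimizer}. Their bounds grow like an unspecified power of $\sigma$.

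The physical question concerns the large scales. The linear model has an infrared divergence: its amplitude is set by the size of the sample or by the external field. One would like to know whether the Burgers nonlinearity $\eta_u$ gives the ripple scales of its own. Moreover, the torus is only a substitute for an infinite film. It is pointed out in \cite[Section 2]{IO19} that removing it requires new arguments, even for weak noise. Our first result identifies the scales.

\begin{theorem}[Scaling law]\label{thm:scaling}
For every $s\in(\frac14,\frac34)$ there is $C<\infty$ such that for all $\sigma\ge1$, with probability at least $1-3\exp(-\sigma^{6/5})$, every minimizer of \eqref{eq:tot} satisfies
\[
\frac1C\,\sigma^{\frac25+\frac45s}\le\||\partial_1|^su\|_{L^2(\TT^2)}\le C\sigma^{\frac25+\frac45s},
\qquad \|u\|_{L^2(\TT^2)}\le C\sigma^{\frac35}\log^{\frac14}(1+\sigma).
\]
\end{theorem}

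For $\vl$ all these norms are of order $\sigma$.

Strong noise is the same as large volume. Put $L=\sigma^{4/5}$, $T=L^{3/2}$, $u(x)=L^{1/2}\hat u(Lx_1,Tx_2)$ and $\xi(x)=L^{5/4}\hat\xi(Lx_1,Tx_2)$. Then $\hat\xi$ is white noise on the torus $\Lambda:=[0,L)\times[0,T)$. After dropping the hats, $L^{-1/2}E_{tot}$ becomes the case $\mu=0$ of
\begin{equation}\label{eq:E}
E(u):=\EE(u)+\int_\Lambda(\mu u^2-2\xi u)\dd x,\qquad
\EE(u):=\int_\Lambda\Big((\partial_1u)^2+(|\partial_1|^{-\frac12}\eta_u)^2\Big)\dd x .
\end{equation}
We have restored the Zeeman term of \cite[Section 2]{IO19}, with external field $\mu\ge0$. \emph{All constants below are independent of $L\ge1$ and uniform for $\mu$ in bounded subsets of $[0,\infty)$.}

Let $\langle\cdot\rangle$ denote the expectation conditioned on an arbitrary event of probability at least $e^{-T}$. The unconditioned expectation is the main example. We write
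\[
\av f:=\Big\langle\frac1{|\Lambda|}\int_\Lambda f\dd x\Big\rangle,\qquad
\|f\|_q:=\av{|f|^q}^{1/q},\qquad \delta_hf:=f(\cdot+he_1)-f .
\]

\begin{theorem}[Volume-independent bounds]\label{thm:uniform}
There is a constant $h_0>0$ such that every measurable choice $u$ of a minimizer of \eqref{eq:E} satisfies
\begin{gather}
\|\delta_hu\|_2\sim h^{\frac34}\quad\text{for }0<h\le h_0,\label{eq:small}\\
\|\delta_hu\|_2\lesssim\big(h\log(2+h)\big)^{\frac14}\quad\text{and}\quad
\|\delta_hu\|_{10/3}\lesssim h^{\frac38}\quad\text{for }h>0,\qquad \mu\|u\|_2^2\lesssim1.\label{eq:large}
\end{gather}
\end{theorem}

In the linear model, the growth $h^{3/4}$ persists up to $h\sim\min\{L,\mu^{-1/2}\}$.

These bounds allow us to remove the torus. Let $\mathcal X$ be the Fr\'echet space of functions on $\RR^2$ with $\int_{|x_2|<R}u^2(1+|x_1|)^{-\beta}\dd x<\infty$ for all $R<\infty$ and $\beta>\frac32$. The Euler--Lagrange equation involves the longitudinal stray field $H=R_1\eta_u$, where $R_1=|\partial_1|^{-1}\partial_1$. Its part $H^{(\rho)}$ between the scales $\rho$ and $1/\rho$ is the convolution of $\eta_u$ with a Schwartz function of $x_1$ (see Section \ref{sec:notation}). It is therefore defined for all $u\in\mathcal X$.

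\begin{definition}\label{def:gs}
A random pair $(\xi,u)\in H^{-2}_{loc}(\RR^2)\times\mathcal X$ is a \emph{ground state of the infinite film} if the following holds. First, $H^{(\rho)}\in L^2_{loc}$, and $H^{(\rho)}$ and $uH^{(\rho)}$ converge in probability in $H^{-3}_{loc}$ as $\rho=2^{-n}\downarrow0$. Second, their limits $H$ and $uH$ almost surely satisfy
\begin{gather}
-\partial_2H+\partial_1\big(-\partial_1^2u+\mu u+uH-\xi\big)=0,\label{eq:EL}\\
\int\Big((\partial_1\tau)^2+(\mu+H)\tau^2+\big(|\partial_1|^{-\frac12}(\eta_{u+\tau}-\eta_u)\big)^2\Big)\dd x\ge0
\quad\text{for all }\tau\in\partial_1C_c^\infty(\RR^2).\label{eq:min}
\end{gather}
\end{definition}

A test function has finite stray field energy exactly when it lies in $\partial_1C_c^\infty$. For such $\tau$, equation \eqref{eq:EL} says that the first variation vanishes. The left-hand side of \eqref{eq:min} is then $E(u+\tau)-E(u)$.

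\begin{theorem}[Infinite film]\label{thm:plane}
Let $u$ be as in Theorem \ref{thm:uniform}. Let $z\in\Lambda$ and $\vartheta\in[0,1]$ be uniformly distributed, with $\xi,z,\vartheta$ independent. With $S_cx:=(x_1-cx_2,x_2)$, consider the pair
\[
\big(\xi(z+S_c\,\cdot),\ u(z+S_c\,\cdot)-c\big).
\]
In each of the following cases its laws are tight as $L\to\infty$, and every limit point is a ground state of the infinite film.
\begin{enumerate}[label=(\roman*)]
\item $\mu>0$ and $c=0$. In this case the limit is stationary, $\xi$ is white noise on $\RR^2$, and \eqref{eq:small}--\eqref{eq:large} hold with averages over the unit square.
\item $\mu\ge0$ and $c=u(z)+\vartheta$. In this case, on every bounded open set, the limiting law of $\xi$ is absolutely continuous with respect to that of white noise.
\end{enumerate}
\end{theorem}

Part (i) removes the periodicity from the model of \cite{IO19}, for every noise strength. Part (ii) covers zero field. In the reduced model, the Galilean map $u\mapsto u\circ S_c-c$ is what remains of a rotation of the film. So (ii) describes the film in coordinates aligned with the local magnetization.

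\begin{remark}
Let $d$ be the exchange length, $t$ the thickness, $Q$ the anisotropy and $\ell$ the grain size, as in \cite[Section 2]{IO19}. The units of \eqref{eq:E} correspond to the wavelength $d^2t^{-1/5}(Q\ell)^{-4/5}$ and the amplitude $(Q\ell/t)^{2/5}$. Dimensional analysis singles out these scales. The theorems show that they govern the ground state however large the film and however weak the field.
\end{remark}

\begin{remark}
We do not prove that $\frac14$ is the true roughness exponent. In particular, for $\mu=0$ we do not decide whether $\|u\|_2$ stays bounded as $L\to\infty$. Nor do we prove uniqueness of the limit points. In contrast to \cite{IORT23}, we use that the noise is Gaussian.
\end{remark}

Singular SPDEs with a damping potential, such as the $\Phi^4$ models, have been solved in infinite volume \cite{MW17,GH19}. There the potential bounds the solution itself. Here the nonlinearity is conservative and only controls increments. A closer relative is the Kuramoto--Sivashinsky equation, for which Otto \cite{Ott09} and Goldman, Josien and Otto \cite{GJO15} bounded fractional derivatives up to a logarithm of the volume.

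Several ingredients are taken from earlier work. The coercive K\'arm\'an--Howarth--Monin identity is from \cite{GJO15}, see also \cite{GP13}, and was applied to the ripple in \cite{IORT23}. We use a variant of it together with the commutator of \cite{CET94}. The exponent $\frac14$ comes from a comparison with one-sided Lipschitz functions. This is a form of the arguments by characteristics and by the Hopf--Lax formula in \cite{DKO06,Ott09,OS10,LO18}. Families of linear solutions indexed by a frozen coefficient were used by Otto and Weber \cite{OW19}. Shear invariance of the noise is a familiar tool for random actions \cite{BCK14,OP26}. Entropy and transport inequalities have been used to control Gaussian suprema \cite{Aug19,EL19,CR23} and infinite-volume measures \cite{DS26}.

\subsection{Notation}\label{sec:notation}
Let $\mathcal W$ be the Hilbert space of functions on $\Lambda$ with zero average in $x_1$ and finite squared norm $\int(\partial_1u)^2+(|\partial_1|^{-1/2}\partial_2u)^2$. It embeds into $L^4$, and $\EE$ is continuous on it \cite[Section 3 and Appendix B]{IORT23}. A \emph{simple field} is a measurable function of $\xi$ that takes finitely many values in $\mathcal W\cap C^\infty$. We set
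\[
p:=\tfrac{10}3,\qquad M=M(u):=\sup_{h>0}h^{-\frac38}\|\delta_hu\|_p,\qquad
\phi_u:=|\partial_1|^{-1}\eta_u,\qquad [f]:=\||\partial_1|^{\frac12}f\|_2 .
\]
Thus $H=\partial_1\phi_u$. By Plancherel's identity, $\|\delta_hf\|_2\lesssim|h|^{1/2}[f]$ and
\begin{equation}\label{eq:half}
\av{f|\partial_1|g}=\frac1{2\pi}\int_\RR\av{\delta_hf\,\delta_hg}\frac{\dd h}{h^2}.
\end{equation}

Fix an even Schwartz function $\varphi$ on $\RR$ whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. We write $f_r$ for the convolution of $f$ with $r^{-1}\varphi(\cdot/r)$ \emph{in $x_1$ only}. This operation commutes with the shears $S_c$. Put $\Delta_\rho f:=f_{\rho/2}-f_\rho$ and $H^{(\rho)}:=H_\rho-H_{1/\rho}$. Minkowski's inequality gives
\begin{equation}\label{eq:moll}
\|f-f_r\|_q+r\|\partial_1f_r\|_q+r\||\partial_1|f_r\|_q+r^2\|\partial_1^2f_r\|_q\lesssim\int_\RR\|\delta_{rh}f\|_q\frac{\dd h}{1+h^2}.
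\end{equation}
The mollified field solves the Burgers equation with forcing
\begin{equation}\label{eq:f}
f^{(r)}:=\partial_2u_r-u_r\partial_1u_r=(\eta_u)_r+\tfrac12\partial_1b^{(r)},\qquad b^{(r)}:=(u^2)_r-(u_r)^2 .
\end{equation}
Both $b^{(r)}$ and $r\partial_1b^{(r)}$ are integrals of $(\delta_{rh}u-\delta_{rh'}u)^2$ against fixed Schwartz functions of $(h,h')$. Hence
\begin{equation}\label{eq:comm}
\|b^{(r)}\|_{p/2}+r\|\partial_1b^{(r)}\|_{p/2}\lesssim r^{\frac34}M^2 .
\end{equation}

\subsection{Strategy of the proofs}
Where $u$ is close to a constant $c$, its small scales follow the linear model with $\partial_2$ replaced by
\[
D_c:=\partial_2-c\partial_1 .
\]
We have no bound on $c$ that is uniform in $L$ and $\mu$, so the decomposition $u=\vl+w$ does not give uniform estimates. Instead we complete the square around the linear solution that belongs to the local value of $c$. The divergent constant is the same for all $c$. The errors are cubic in the increments of $u$, while the Burgers term controls the power $\frac{10}3$.

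The price is that $c$ depends on the noise. However, the Burgers equation is an $L^1$-contraction, and so the field $c$ can be encoded with bounded entropy per unit area. Talagrand's inequality then replaces $\xi$ by a white noise that is independent of the code, up to an error in $L^2$.

We carry this out for a regularized energy. For $N\in\mathbb N$, let $\Pi_N$ project onto the modes $|k_1|\le N$, and let $E_N$ be \eqref{eq:E} with $\xi$ replaced by $\Pi_N\xi$. Almost surely $\Pi_N\vl\in\mathcal W$, so $E_N$ is continuous on $\mathcal W$. Here $\vl$ always refers to $\mu=0$. Set
\[
\lambda(k):=k_1^2+\frac{k_2^2}{|k_1|},\qquad \mathsf c_N:=\frac1{|\Lambda|}\sum_{k:\,1\le|k_1|\le N}\frac1{\lambda(k)} .
\]
All constants are independent of $N$.

\begin{theorem}[Extensivity]\label{thm:ext}
There is a constant $C$ such that $|\Lambda|^{-1}\langle\min E_N\rangle+\mathsf c_N\le C$, and every simple field $u$ satisfies
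\[
|\Lambda|^{-1}\langle E_N(u)\rangle+\mathsf c_N\ge\tfrac1CM(u)^p+\mu\|u\|_2^2-C .
\]
\end{theorem}

\begin{proposition}\label{prop:almost}
Let $u$ be a simple field with $|\Lambda|^{-1}\langle E_N(u)\rangle+\mathsf c_N\lesssim1$. Then \eqref{eq:large} holds, and \eqref{eq:small} holds for $2/N\le h\le h_0$. Moreover, for $h>0$ and $0<\rho\le1$,
\begin{equation}\label{eq:G}
\|\delta_h\phi_u\|_2\lesssim h^{\frac14}+h^{\frac12},\qquad
\|G^{(\rho)}\|_1\lesssim\rho^{\frac18},\quad\text{where }G^{(\rho)}:=(1+\partial_1)^{-1}(\Delta_\rho\phi_u\,\partial_1u).
\end{equation}
\end{proposition}

The next lemma links these statements to the minimizers of \cite{IORT23}.

\begin{lemma}\label{lem:approx}
Let $u$ be a measurable choice of a minimizer. There are simple fields $u^{(N)}$ that satisfy the assumption of Proposition \ref{prop:almost} and for which, almost surely,
\[
u^{(N)}\to u\ \text{ in }L^2_{x_2}H^{1/2}_{x_1},\qquad \phi_{u^{(N)}}\to\phi_u\ \text{ in }L^2,\qquad E_N(u^{(N)})-\min E_N\to0 .
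\]
\end{lemma}

\begin{proof}
We use the following results from \cite[Theorem 1.15 and Corollaries 1.16, 5.4, 5.7]{IORT23}, rescaled to $\Lambda$. The product $F=\vl R_1\partial_2\vl$ exists as the limit in mean of centered mollified products. The triple $(\xi,\vl,F)$ is an integrable random element of a product of separable H\"older spaces, with exponents just below $-\frac54,\frac34,-\frac34$. The functional $E_{ren}$ on $\mathcal W$ is determined by this triple and has minimizers. Along a convergent sequence of triples, the functionals are equi-coercive and converge both pointwise and in the sense of $\Gamma$-convergence in $L^2$. In particular their minima converge. Adding the nonnegative $L^2$-continuous term $\mu\int(\vl+w)^2$ changes none of this.

The conditional expectation of the triple given $\Pi_N\xi$ is $(\Pi_N\xi,\Pi_N\vl,\Pi_N\vl\,R_1\partial_2\Pi_N\vl)$. The associated functional is $E_N(\Pi_N\vl+\cdot)$ up to an additive constant. By martingale convergence, for $u=\vl+w$ we almost surely have
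\[
\eps_N:=E_N(\Pi_N\vl+w)-\min E_N\to0 .
\]
The first two convergences also hold for $\Pi_N\vl+w$, because $\phi_u=|\partial_1|^{-1}\partial_2u-\frac12R_1u^2$ and $|\partial_1|^{-1}\partial_2\vl\in L^2$.

Take a dense sequence $(g^m)$ of smooth functions in $\mathcal W$. If $\eps_N\le1$, select the first $g^m$ that is within $1/N$ of $\Pi_N\vl+w$ in norm and in energy. Otherwise select the first $g^m$ with $E_N(g^m)\le\min E_N+1$. Let $u^{(N)}=g^m$ if $m\le m_N$, and $u^{(N)}=0$ otherwise. Note that $E_N(g^m)\le\min E_N+2\le2$ and $E_N(0)=0$. By monotone convergence and Theorem \ref{thm:ext}, the required energy bound holds for $m_N$ large. We also take $m_N$ so large that $m>m_N$ has probability at most $2^{-N}$, and conclude by the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Apply Proposition \ref{prop:almost} to $u^{(N)}$. The upper bounds pass to the limit by Fatou's lemma. So does the lower bound, since $M(u^{(N)})\lesssim1$ makes $|\delta_hu^{(N)}|^2$ uniformly integrable. For later use we note that \eqref{eq:G} also holds for $u$. Indeed, the identity
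\begin{equation}\label{eq:Gid}
(1+\partial_1)G^{(\rho)}=\partial_1(u\,\Delta_\rho\phi_u)-u\,\partial_1\Delta_\rho\phi_u
\end{equation}
shows that $G^{(\rho)}\in L^1$ depends continuously on $(u,\phi_u)\in L^2\times L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
We work on $\Lambda$, where $T=\sigma^{6/5}$. For $\frac14<s<\frac34$, Theorem \ref{thm:uniform} gives
\[
\||\partial_1|^su\|_2^2\sim\int_0^\infty\|\delta_hu\|_2^2\frac{\dd h}{h^{1+2s}}\sim_s1,\qquad
\|u\|_2\le\frac1L\int_0^L\|\delta_hu\|_2\dd h\lesssim(L\log(2+L))^{\frac14}.
\]
After rescaling, these are the three claimed inequalities in mean square. Suppose that the event that some minimizer violates a given one of them has probability at least $e^{-T}$. By the measurable selection theorem, this event is measurable up to a null set, and a violating minimizer can be chosen measurably on it. Conditioning on the event gives a contradiction if $C$ is large.
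\end{proof}

\subsection{Outline}
Section \ref{sec:burgers} contains two estimates for the Burgers equation with rough forcing. Section \ref{sec:stoch} provides the Gaussian estimates and the decoupling. Theorem \ref{thm:ext} and Proposition \ref{prop:almost} are proved in Section \ref{sec:ren}, and Theorem \ref{thm:plane} in Section \ref{sec:plane}.

\section{Estimates for the Burgers equation}\label{sec:burgers}

The energy $\EE(u)$ diverges as $N\to\infty$. We therefore only assume that $u$ has bounded energy after rough parts have been subtracted.

\begin{definition}
A simple field $u$ has a \emph{splitting of size $(A,K)$} if there are random fields $v$ and $\phi$ such that for all $h$
\[
\|\partial_1(u-v)\|_2+[\phi_u-\phi]\le A,\qquad \|\delta_hv\|_p\le K|h|^{\frac34},\qquad \|\delta_h\phi\|_8\le K\min\{|h|,1\}^{\frac14}.
\]
\end{definition}

Since $\eta_u=|\partial_1|(\phi_u-\phi)+|\partial_1|\phi$, a splitting and \eqref{eq:moll} give
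\begin{gather}
\|\delta_hu\|_2\le A|h|+K|h|^{\frac34},\label{eq:split1}\\
(\eta_u)_r=\eta'+\eta''\quad\text{with}\quad\|\eta'\|_2\lesssim Ar^{-\frac12},\quad\|\eta''\|_8\lesssim Kr^{-\frac34}.\label{eq:split2}
\end{gather}

\begin{proposition}\label{prop:HKM}
If $u$ has a splitting of size $(A,K)$, then $M(u)\lesssim1+A^{3/5}+K$.
\end{proposition}

\begin{proof}
Fix $h>0$ and let $\rho=\kappa h$, with $\kappa\in(0,1)$ to be chosen. For $0<h'\le h$, the increment $z:=\delta_{h'}u_\rho$ satisfies
\[
\partial_2z-u_\rho\partial_1z-z\,\partial_{h'}z=\delta_{h'}f^{(\rho)},\qquad \partial_1u_\rho=\partial_{h'}z-\partial_1z .
\]
Multiply the first equation by $|z|^{4/3}$, integrate by parts, and use the second. This gives $\frac6{35}\partial_{h'}\av{|z|^p}=-\av{\delta_{h'}f^{(\rho)}|z|^{4/3}}$. We integrate in $h'$ and use \eqref{eq:f} and $\|u-u_\rho\|_p\lesssim\rho^{3/8}M$ to obtain
\begin{equation}\label{eq:HKM}
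\|\delta_hu\|_p^p\lesssim\rho^{\frac54}M^p+h\sup_{h'}\av{|\delta_{h'}b^{(\rho)}|\,|z|^{\frac13}|\partial_1z|}+h\sup_{h'}\av{|\delta_{h'}(\eta_u)_\rho|\,|z|^{\frac43}} .
\end{equation}
By \eqref{eq:moll}, \eqref{eq:comm} and H\"older's inequality, the second term is
\[
\lesssim h\cdot\rho^{\frac34}M^2\cdot(h^{\frac38}M)^{\frac13}\cdot\rho^{-\frac58}M=\kappa^{\frac18}h^{\frac54}M^p .
\]
Call the third term $I$. For $h\ge1$, \eqref{eq:split2} gives
\[
I\lesssim_\kappa h^{\frac12}(A+K)(h^{\frac38}M)^{\frac43}\le h^{\frac54}(A+K)M^{\frac43}.
\]
For $h\le1$, let $z':=\delta_{h'}v_\rho$. Then $|z|^{4/3}\lesssim|z|^{5/6}|z-z'|^{1/2}+|z'|^{4/3}$. We use this against $\eta'$, and \eqref{eq:split1} against $\eta''$:
\begin{align*}
I&\lesssim h\|\eta'\|_2\Big(\|z\|_p^{\frac56}\|z-z'\|_2^{\frac12}+\|z'\|_p^{\frac43}\Big)+h\|\eta''\|_8\|z\|_2^{\frac43}\\
&\lesssim_\kappa h^{\frac{21}{16}}A^{\frac32}M^{\frac56}+h^{\frac32}AK^{\frac43}+h^{\frac54}K(A+K)^{\frac43},
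\end{align*}
where the supremum over $h'$ is understood. Divide \eqref{eq:HKM} by $h^{5/4}$ and take the supremum over $h$. Since $M<\infty$, the first two terms can be absorbed for a small universal $\kappa$. With $X_0:=1+A^{3/5}+K$ we are left with
\[
M^{\frac{10}3}\lesssim X_0^2M^{\frac43}+X_0^{\frac52}M^{\frac56}+X_0^{\frac{10}3},
\]
which implies $M\lesssim X_0$.
\end{proof}

The absorption works because $\frac38>\frac13$. To get below $\frac13$ on large scales we use a nonlocal entropy.

\begin{proposition}\label{prop:quarter}
If $u$ has a splitting with $A,K\lesssim1$, then $\|\delta_hu\|_2\lesssim\varpi(h):=(h\log(2+h))^{1/4}$ for all $h>0$.
\end{proposition}

\begin{proof}
Let $B:=1+\sup_{h>0}\|\delta_hu\|_2/\varpi(h)$, which is finite. By \eqref{eq:split1} it suffices to estimate $\delta_lu$ for $l\ge2$. Put $\nu:=\varpi(l)/l$. Let $\mathcal K\subset L^2(\RR/L\ZZ)$ be the closed convex set of functions $g$ with $\partial_1g\le\nu$. For each $x_2$, let $\tilde u(\cdot,x_2)$ be the orthogonal projection of $u(\cdot,x_2)$ onto $\mathcal K$. The projection is a contraction and commutes with translations. Hence $\tilde u(\cdot,x_2)\in H^1$ and $\|\delta_h\tilde u\|_2\le\|\delta_hu\|_2$. The function $m:=\nu x_1-\tilde u$ is nondecreasing in $x_1\in\RR$.

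\step1{Entropy inequality} We claim that
\begin{equation}\label{eq:entropy}
\tfrac\nu2\|u-\tilde u\|_2^2\le\av{\tilde u\,\eta_u}.
\end{equation}
For smooth periodic $g$ and small $|t|$, the function $\nu x_1-m(x_1+tg(x_1),x_2)$ lies in $\mathcal K$. Differentiating its squared distance to $u$ at $t=0$ gives $(u-\tilde u)\partial_1m=0$. So $\partial_1\tilde u=\nu$ almost everywhere on $\{u\ne\tilde u\}$. Next, the projection is the gradient of $g\mapsto\frac12\|g\|_{L^2}^2-\frac12\operatorname{dist}^2(g,\mathcal K)$. Therefore $\int_\Lambda\tilde u\,\partial_2u=0$, and
\[
\int_\Lambda\tilde u\,\eta_u=\frac12\int_\Lambda u^2\partial_1\tilde u=\frac12\int_\Lambda(u^2-\tilde u^2)\partial_1\tilde u=\frac\nu2\int_\Lambda(u^2-\tilde u^2).
\]
Since $0\in\mathcal K$, we have $\int\tilde u(u-\tilde u)\ge0$. This gives \eqref{eq:entropy}.

\step2{Increments of $\tilde u$} Let $0<h\le l$ and choose an integer $n$ with $l\le nh\le2l$. The increment $\delta_{nh}m$ is a sum of $n$ translates of $\delta_hm\ge0$. Thus
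\[
n\|\delta_hm\|_2^2\le\|\delta_{nh}m\|_2^2\lesssim B^2\varpi(l)^2,\qquad\text{while}\qquad\|\delta_hm\|_1=\nu h .
\]
As $\delta_h\tilde u=\nu h-\delta_hm$, interpolation gives
\begin{equation}\label{eq:tilde}
\|\delta_h\tilde u\|_q\lesssim B\varpi(l)(h/l)^{1/q}\qquad\text{for }1\le q\le2 .
\end{equation}
In \eqref{eq:half} we use \eqref{eq:split1} for $h\le l^{-2}$, \eqref{eq:tilde} for $l^{-2}\le h\le l$, and the definition of $B$ for $h\ge l$. The result is $[\tilde u]^2\lesssim B^2\varpi(l)^2\,l^{-1}\log l$.

\step3{Conclusion} By \eqref{eq:half}, the Cauchy--Schwarz inequality for $|h|\ge1$, and \eqref{eq:tilde} with $q=\frac87$,
\[
\av{\tilde u\,\eta_u}\lesssim(A+K)[\tilde u]+\int_0^1\|\delta_h\tilde u\|_{8/7}\|\delta_h\phi\|_8\frac{\dd h}{h^2}\lesssim B\varpi(l)\Big(\frac{\log l}l\Big)^{\frac12}.
\]
So \eqref{eq:entropy} gives $\|u-\tilde u\|_2\lesssim B^{1/2}\varpi(l)$. Since $\delta_l\tilde u\le\varpi(l)$, the positive part of $\delta_lu$ has norm $\lesssim B^{1/2}\varpi(l)$. The field $-u(x_1,-x_2)$ has a splitting of the same size, so the same holds for the negative part. Hence $B\lesssim B^{1/2}$.
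\end{proof}

\section{Stochastic estimates in a random frame}\label{sec:stoch}

\subsection{The linear solutions}
Let $\gamma:=\lceil T/L\rceil L/T\in[1,2]$ and $\Gamma:=\gamma\ZZ$. For $c\in\Gamma$, the shear $S_c$ maps the torus $\Lambda$ to itself and preserves the law of white noise. Let $\zeta$ be a white noise on $\Lambda$, and let $\zeta^>$ be its projection onto $1\le|k_1|\le N$. Define $v^c$ and $\phi^c$, with the same Fourier support, by
\begin{equation}\label{eq:lin}
-\partial_1^2v^c-D_c\phi^c=\zeta^>,\qquad\phi^c=|\partial_1|^{-1}D_cv^c .
\end{equation}
Then $(v^c,\phi^c)\circ S_c$ has the same law as $(v^0,\phi^0)$. The centered energy density is
\[
Q^c:=(\partial_1v^c)^2+\frac1{2\pi}\int_\RR(\delta_h\phi^c)^2\frac{\dd h}{h^2}-\mathsf c_N .
\]
For fields $(Z^c)_{c\in\Gamma}$ that are functions of $\zeta$, we write $Z^c=\OO(\beta)$ if $\sup_{c,x}\langle|Z^c(x)|^q\rangle^{1/q}\lesssim_q\beta$ for all $q<\infty$.

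\begin{lemma}\label{lem:gauss}\hfill
\begin{enumerate}[label=(\roman*)]
\item $v^c,\phi^c=\OO(1)$, $\delta_hv^c=\OO(|h|^{3/4})$ and $\delta_h\phi^c=\OO(|h|^{1/4})$. For $2/N\le h\le\frac1{20}$, the variance of $\delta_hv^c$ is $\gtrsim h^{3/2}$.
\item For $j\in\Gamma$ with $|j|\le6$, we have $\partial_1(v^{c+j}-v^c)=\OO(1)$ and $\delta_h(\phi^{c+j}-\phi^c)=\OO(|h|^{3/4})$.
\item The products $\phi^c\partial_1v^c$ and $v^c\phi^c\partial_1v^c$ have the form $(1+\partial_1)\OO(1)$. For $\rho\le1$, we have $\Delta_\rho\phi^c\,\partial_1v^c=(1+\partial_1)\OO(\rho^{1/8})$.
\item $Q^c=\OO(1)+\partial_1\OO(1)+D_c\OO(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By shear invariance we may take $c=0$. All fields are polynomials of degree at most three in $\zeta$, so by hypercontractivity it suffices to bound second moments. For $|k_1|\ge1$ and $\alpha\in[1,2]$, comparison with an integral gives
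\begin{equation}\label{eq:sum}
\frac1T\sum_{k_2}\lambda(k)^{-\alpha}\sim|k_1|^{\frac32-2\alpha}.
\end{equation}
For a stationary field $g$, let $\hat g(k_1):=L^{-1}\int_0^Le^{-ik_1x_1}g(x_1,0)\dd x_1$. We call $L\langle|\hat g(k_1)|^2\rangle$ its spectrum.

(i) The symbols of $v^0$ and $\phi^0$ are $1/\lambda$ and $ik_2/(|k_1|\lambda)$. By \eqref{eq:sum}, their spectra on $1\le|k_1|\le N$ are $\sim|k_1|^{-5/2}$ and $\lesssim|k_1|^{-3/2}$. Summing over $k_1$ gives the upper bounds. For the lower bound, keep only $1/h\le k_1\le2/h$.

(ii) Let $\lambda':=\lambda(k_1,k_2-jk_1)$. Then $\lambda'\sim\lambda$ and $|\lambda'-\lambda|\lesssim|k_1|+|k_2|\lesssim|k_1|^{-1/2}\lambda$. Hence the symbols of $v^j-v^0$ and $\phi^j-\phi^0$ are $\lesssim|k_1|^{-1/2}\lambda^{-1}$ and $\lesssim|k_1|^{-1}\lambda^{-1/2}$. Their spectra are $\lesssim|k_1|^{-7/2}$ and $\lesssim|k_1|^{-5/2}$, which suffices.

(iii) On a line $x_2=\mathrm{const}$, the Gaussian fields $v^0$ and $\phi^0$ are independent, because their covariance is a sum of terms that are odd in $k_2$. Let $g=v^0$ or $g=\frac12(v^0)^2$. The second moment of $(1+\partial_1)^{-1}(\phi^0\partial_1g)$ is
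\[
\sum_{k_1,k_1'}\frac{|k_1'|^2\langle|\hat\phi^0(k_1)|^2\rangle\langle|\hat g(k_1')|^2\rangle}{1+(k_1+k_1')^2}
\lesssim\sum_{k_1'}|k_1'|^{\frac34}\langle|\hat g(k_1')|^2\rangle\lesssim1 .
\]
Here we bounded the spectrum of $\phi^0$ by $C(1+|k_1|)^{-5/4}$, and then used $\delta_hg=\OO(\min\{|h|,1\}^{3/4})$. The spectrum of $\Delta_\rho\phi^0$ vanishes for $|k_1|\le1/(2\rho)$, so it obeys the same bound with an extra factor $\rho^{1/4}$.

(iv) The field $Q^0+\mathsf c_N$ is the squared norm of a stationary Gaussian field with values in $\RR\oplus L^2(\mathrm dh/2\pi h^2)$. Its symbol has squared norm $1/\lambda$. So $Q^0$ is centered. By Wick's formula, $Z:=(1-\partial_1^2-\partial_2^2)^{-1}Q^0$ satisfies
\[
\langle Z^2+|\nabla Z|^2\rangle\le\frac2{|\Lambda|^2}\sum_{|k_1|,|k_1'|\ge1}\frac1{\lambda(k)\lambda(k')(1+|k+k'|^2)} .
\]
By \eqref{eq:sum}, both $1_{|k_1|\ge1}/\lambda$ and $(1+|k|^2)^{-1}$ have bounded $\ell^{3/2}$-norm for the measure $|\Lambda|^{-1}\sum_k$. Young's convolution inequality bounds the sum. Finally, $Q^0=Z-\nabla\cdot\nabla Z$.
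\end{proof}

\subsection{Decoupling the frame from the noise}
We need Talagrand's inequality for the standard Gaussian measure on $\RR^{\mathbb N}$ \cite[Theorem 1.1]{Tal96}. Applied to the Fourier coefficients of $\xi$, it says the following. If the law of $\xi$ has relative entropy $D$ with respect to white noise, then the infimum of the expectation of $\int_\Lambda(\xi-\zeta)^2$ over all couplings with a white noise $\zeta$ is at most $2D$.

\begin{lemma}\label{lem:decouple}
Let $u$ be a simple field or a minimizer, and let $1\le r\le L$. Assume that
\[
\Theta_r:=2+r\|\partial_1u_r\|_1+\|f^{(r)}\|_1<\infty .
\]
\begin{enumerate}[label=(\roman*)]
\item There is a discrete random variable $\lab=\lab(\xi)$ with Shannon entropy $\operatorname{Ent}(\lab)\lesssim|\Lambda|r^{-1}\log\Theta_r$, and a field $U$ determined by $\lab$ with $\|u_r-U\|_1\lesssim\Theta_r$.
\item On an extension of the probability space there is $\zeta$ which, under $\langle\cdot\rangle$, is a white noise independent of $\lab$ and satisfies $\|\xi-\zeta\|_2^2\lesssim r^{-1}\log\Theta_r$.
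\item If $Z^c=\OO(\beta)$ for this $\zeta$, then for all $q<\infty$ and $\eps>0$
\[
\Big\|\max_{c\in\Gamma:\,|c-u_r|\le3}|Z^c|\Big\|_q\lesssim_{q,\eps}\beta\,\Theta_r^\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\lceil T\rceil$ equidistant lines $x_2=t_j$, and set $V_j:=\int_0^L|\partial_1u_r(x_1,t_j)|\dd x_1$. Let $n:=\lceil L/r\rceil$. We shift the lines so that the average over $j$ of $\langle V_j\rangle$ is at most $L\|\partial_1u_r\|_1\le n\Theta_r$. The label $\lab$ is the array of integers
\[
\lab_{ij}:=\lfloor u_r(iL/n,t_j)\rfloor,\qquad0\le i<n .
\]
Since $u_r$ has zero average in $x_1$,
\[
|\lab_{0j}|+\sum_{i=1}^{n-1}|\lab_{ij}-\lab_{i-1,j}|\le2V_j+n .
\]
Thus $\lab$ is determined by $n\lceil T\rceil\lesssim|\Lambda|/r$ integers whose mean absolute values are $\lesssim\Theta_r$ on average. An integer random variable $m$ has entropy at most $C+\log(1+\langle|m|\rangle)$. Subadditivity of the entropy and concavity of the logarithm give the bound on $\operatorname{Ent}(\lab)$.

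Let $u$ and $u'$ be two realizations with the same label, and let $d:=u_r-u_r'$. On the line $t_j$ we have $\int|d|\dd x_1\le L+r(V_j+V_j')$. By \eqref{eq:f},
\[
\partial_2|d|-\tfrac12\partial_1\big((u_r+u_r')|d|\big)\le|f^{(r)}|+|f'^{(r)}| .
\]
We integrate between consecutive lines and find
\[
\int_\Lambda|d|\le|\Lambda|+J(u)+J(u'),\qquad J(u):=r\sum_jV_j+\int_\Lambda|f^{(r)}| .
\]
For each value of $\lab$, choose a realization $u'$ with this label and with $J(u')\le\langle J(u)\,|\,\lab\rangle$. Put $U:=u_r'$. The claim follows from $\langle J(u)\rangle\lesssim|\Lambda|\Theta_r$.

(ii) Consider a value of $\lab$ that has probability $\pi_0>0$ under $\langle\cdot\rangle$. Given this value, $\xi$ is white noise conditioned on an event of probability at least $\pi_0e^{-T}$. Its relative entropy is at most $T+\log(1/\pi_0)$. We couple it to a white noise by Talagrand's inequality, separately for each value. Then $\zeta$ is independent of $\lab$, and $|\Lambda|\|\xi-\zeta\|_2^2\le3(T+\operatorname{Ent}(\lab))$. It remains to note that $T\le|\Lambda|/r$.

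(iii) We may assume that $2q\eps\le1$. The maximum is at most $Z^*(4+|u_r-U|)^\eps$, where $Z^*:=\sup_c|Z^c|(1+|c-U|)^{-\eps}$. With $m:=2/\eps$, the independence of $U$ and $\zeta$ gives
\[
\langle Z^*(x)^m\rangle\le\sum_{c\in\Gamma}\langle|Z^c(x)|^m\rangle\big\langle(1+|c-U(x)|)^{-2}\big\rangle\lesssim_\eps\beta^m .
\]
H\"older's inequality and (i) conclude the proof.
\end{proof}

\section{Galilean renormalization of the energy}\label{sec:ren}

\subsection{Proof of Theorem \ref{thm:ext}}
Let $\theta\ge0$ be the convolution of the hat function $(1-|\cdot|/\gamma)_+$ with an even mollifier supported in $(-1,1)$. Then $\theta$ is smooth and supported in $(-3,3)$, and
\begin{equation}\label{eq:theta}
\sum_{c\in\Gamma}\theta(y-c)=1,\qquad\sum_{c\in\Gamma}c\,\theta(y-c)=y .
\end{equation}
At most six terms of each sum are nonzero.

Let $u$ be a simple field. We apply Lemma \ref{lem:decouple} with $r=1$, and build $v^c,\phi^c$ from the resulting noise $\zeta$. Set
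\[
\chi^c:=\theta(u_1-c),\qquad v:=\sum_c\chi^cv^c,\qquad a:=\sum_c\chi^c\partial_1v^c,\qquad\phi:=\sum_c\chi^c\phi^c ,
\]
and define the finite numbers
\[
\mathsf e^2:=\|\partial_1u-a\|_2^2+[\phi_u-\phi]^2,\qquad X:=1+M+\mathsf e^{\frac35}.
\]
The letter $Y$ denotes a nonnegative field, changing from line to line, with $\|Y\|_q\lesssim_{q,\eps}\Theta_1^\eps$ for all $q<\infty$ and $\eps>0$. It may depend on $h$, with uniform bounds. By Lemma \ref{lem:decouple}(iii), a family $\OO(\beta)$ is bounded by $\beta Y$ on the sets $\{|u_1-c|\le3\}$.

\step1{Coercivity} We claim that
\begin{equation}\label{eq:coerc}
X^p\lesssim1+\mathsf e^2,\qquad\|f^{(r)}\|_{p/2}\lesssim X^2\quad(r\ge\tfrac12),\qquad\Theta_r\lesssim rX^2\quad(r\ge1).
\end{equation}
We have $\partial_1(u-v)=\partial_1u-a-\sum_c\partial_1\chi^c\,v^c$, and the sum is bounded by $Y|\partial_1u_1|$. Next,
\begin{equation}\label{eq:leib}
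\delta_h\phi=\sum_c\chi^c\delta_h\phi^c+B^h,\qquad
|B^h|=\Big|\sum_c\delta_h\chi^c\,\phi^c(\cdot+he_1)\Big|\le Y\min\{1,|\delta_hu_1|\}.
\end{equation}
Indeed, each contributing $c$ is within $3$ of $u_1$ at $x$ or at $x+he_1$, and Lemma \ref{lem:decouple}(iii) applies in both cases. The same formula and bound hold for $v$. Since $\|\delta_hu_1\|_p\lesssim|h|M$, the minimum in \eqref{eq:leib} has $\|\cdot\|_4$-norm $\lesssim(|h|M)^{3/4}$ and $\|\cdot\|_{10}$-norm $\lesssim(|h|M)^{1/4}$. With Lemma \ref{lem:gauss}(i), we see that $v,\phi$ form a splitting with
\begin{equation}\label{eq:AK}
A\lesssim_\eps\mathsf e+\Theta_1^\eps M,\qquad K\lesssim_\eps\Theta_1^\eps X^{\frac34}.
\end{equation}
By \eqref{eq:f}, \eqref{eq:comm} and \eqref{eq:split2}, we have $\|f^{(r)}\|_{p/2}\lesssim A+K+M^2$ for $r\ge\frac12$. In particular $\Theta_1\lesssim X^2+\Theta_1^{1/2}X$, so $\Theta_1\lesssim X^2$. Now \eqref{eq:AK} gives $A\lesssim\mathsf e+X^{6/5}$ and $K\lesssim X^{4/5}$, and the last two claims follow. Proposition \ref{prop:HKM} gives $M\lesssim1+\mathsf e^{3/5}+X^{4/5}$, which implies the first.

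\step2{High frequencies} We claim that
\begin{equation}\label{eq:high}
|\Lambda|^{-1}\langle\EE(u)\rangle-2\av{\xi^>u}\ge\mathsf e^2-\mathsf c_N-C_\eps X^{3+\eps}.
\end{equation}
Since $\av{(\xi-\zeta)^>u}=\av{(\xi-\zeta)^>(u-u_1)}$ is bounded by $C(\log\Theta_1)^{1/2}M$, we may replace $\xi$ by $\zeta$. Completing both squares gives
\begin{equation}\label{eq:square}
|\Lambda|^{-1}\langle\EE(u)\rangle=\mathsf e^2+2\av{a\,\partial_1u+\phi\,\eta_u}-\av{a^2+\phi|\partial_1|\phi}.
\end{equation}
All errors will be measured by the weight
\[
\omega:=1+|u-u_1|+|\partial_1u_1|+|\partial_1^2u_1|+|f^{(1)}|^{\frac12}+|\partial_1u-a|^{\frac12}.
\]
By Step 1, $\|\omega\|_p\lesssim X$. Since $p>3$, it follows that $\av{Y\omega^3}\lesssim_\eps X^{3+\eps}$. Let $w^c:=u-c-v^c$. We have
\[
\partial_1w^c=\partial_1u-a+\sum_{c'}\chi^{c'}\partial_1(v^{c'}-v^c),\qquad
D_c\chi^c=\theta'(u_1-c)\big(f^{(1)}+(u_1-c)\partial_1u_1\big).
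\]
Hence Lemma \ref{lem:gauss}(i) and (ii) give, on $\{|u_1-c|\le3\}$,
\begin{equation}\label{eq:weights}
|u-c|+|w^c|+|\partial_1\chi^c|\le Y\omega,\qquad|\partial_1w^c|+|\partial_1^2\chi^c|+|D_c\chi^c|\le Y\omega^2 .
\end{equation}

For every $c$ we have $\eta_u=D_c(u-c)-(u-c)\partial_1u$. We integrate by parts and use \eqref{eq:lin}:
\begin{align*}
\av{a\,\partial_1u+\phi\,\eta_u}=\sum_c\av{\chi^c(u-c)\zeta^>}
&-\sum_c\av{(u-c)\phi^cD_c\chi^c}-\sum_c\av{(u-c)\partial_1\chi^c\,\partial_1v^c}\\
&-\sum_c\av{\chi^c\phi^c(u-c)\partial_1u}.
\end{align*}
We treat these four sums in (T1)--(T4), and the last term of \eqref{eq:square} in (T5).
\begin{enumerate}[label=\textbf{(T\arabic*)},leftmargin=*]
\item By \eqref{eq:theta}, $\sum_c\chi^c(u-c)=u-u_1$. Since $u_1$ has no modes with $|k_1|\ge1$, the first sum equals $\av{\zeta^>u}$.
\item By \eqref{eq:weights}, the second sum is bounded by $\av{Y\omega^3}$.
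\item We insert $u-c=w^c+v^c$ and integrate by parts:
\[
\av{(u-c)\partial_1\chi^c\,\partial_1v^c}=-\av{v^c\,\partial_1(w^c\partial_1\chi^c)}-\tfrac12\av{(v^c)^2\partial_1^2\chi^c}.
\]
By \eqref{eq:weights}, the sum over $c$ is bounded by $\av{Y\omega^3}$.
\item We write $(u-c)\partial_1u=(u-c)\partial_1w^c+w^c\partial_1v^c+v^c\partial_1v^c$. The first part is covered by \eqref{eq:weights}. By Lemma \ref{lem:gauss}(iii), the other two contribute $\av{\OO(1)(1-\partial_1)(\chi^cw^c)}$ and $\av{\OO(1)(1-\partial_1)\chi^c}$. So the fourth sum is also bounded by $\av{Y\omega^3}$.
\item By convexity, $a^2\le\sum_c\chi^c(\partial_1v^c)^2$. By convexity and \eqref{eq:leib},
\[
\av{(\delta_h\phi)^2}\le\sum_c\av{\chi^c(\delta_h\phi^c)^2}+C_\eps X^{2+\eps}\min\{|h|,1\}^{\frac54}.
\]
Thus \eqref{eq:half} gives $\av{a^2+\phi|\partial_1|\phi}\le\mathsf c_N+\sum_c\av{\chi^cQ^c}+C_\eps X^{2+\eps}$. By Lemma \ref{lem:gauss}(iv), integration by parts and \eqref{eq:weights}, the sum is bounded by $\av{Y\omega^2}$.
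\end{enumerate}
This proves \eqref{eq:high}.

\step3{Low frequencies} For dyadic $r\in[1,L]$, let $\xi^{(r)}$ be the projection of $\xi$ onto $\frac1{2r}\le|k_1|<\frac1r$. These shells cover all modes with $0<|k_1|<1$. We claim that
\begin{equation}\label{eq:low}
|\av{\xi^{(r)}u}|\lesssim_\eps r^{-\frac18+\eps}X^{3+2\eps}.
\end{equation}
On the left we may replace $u$ by $y:=u_{r/2}-u_{2r}$, which satisfies $\|y\|_p\lesssim r^{3/8}X$. For this step only, let $\zeta$ be the noise given by Lemma \ref{lem:decouple} at scale $r$, and let $\chi^c:=\theta(u_r-c)$. Replacing $\xi$ by $\zeta$ costs at most $C(r^{-1}\log\Theta_r)^{1/2}r^{3/8}X$, which is acceptable by \eqref{eq:coerc}.

The shell contains $\lesssim L/r$ values of $k_1$. Therefore $Z^c:=(1+D_c)^{-1}\zeta^{(r)}=\OO(r^{-1/2})$, and
\[
\av{\zeta^{(r)}y}=\sum_c\av{Z^c(1-D_c)(\chi^cy)}.
\]
We have $D_cu_\rho=f^{(\rho)}+(u_\rho-c)\partial_1u_\rho$. So on $\{|u_r-c|\le3\}$,
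\[
|D_cy|+|D_c\chi^c|\lesssim g:=\sum_{\rho\in\{r/2,r,2r\}}\Big(|f^{(\rho)}|+(1+|u_\rho-u_r|)|\partial_1u_\rho|\Big),
\]
and $\|g\|_{p/2}\lesssim X^2$ by \eqref{eq:moll} and \eqref{eq:coerc}. Lemma \ref{lem:decouple}(iii) with $q=10$ gives
\[
|\av{\zeta^{(r)}y}|\lesssim_\eps r^{-\frac12}\Theta_r^\eps(1+\|y\|_p)(1+\|g\|_{p/2}),
\]
which proves \eqref{eq:low}.

\step4{Lower bound} We sum \eqref{eq:low} over $r$ and combine it with \eqref{eq:high}, taking $\eps=\frac1{10}$. The total error is $\lesssim X^{16/5}$. Since $\frac{16}5<p$, \eqref{eq:coerc} and Young's inequality give
\begin{equation}\label{eq:lower}
|\Lambda|^{-1}\langle E_N(u)\rangle+\mathsf c_N\ge\tfrac12\mathsf e^2+\mu\|u\|_2^2-C .
\end{equation}
As $M^p\lesssim1+\mathsf e^2$, this is the claimed lower bound.

\step5{Upper bound} By Talagrand's inequality there is a white noise $\zeta$ with $\|\xi-\zeta\|_2^2\le3T/|\Lambda|\le3$. We use the associated $v^0\in\mathcal W$ as a competitor. The quadratic part of $\EE(v^0)$ has mean density $\mathsf c_N=\av{\zeta^>v^0}$. The cubic part is odd in $\zeta$ and has mean zero. Hence, by Lemma \ref{lem:gauss}(i) and \eqref{eq:half},
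\[
|\Lambda|^{-1}\langle E_N(v^0)\rangle+\mathsf c_N\le\tfrac14[(v^0)^2]^2+\mu\|v^0\|_2^2+2\|\xi-\zeta\|_2\|v^0\|_2\lesssim1 .
\]
This completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:almost}}
We keep the notation of Steps 1 and 2 above. By \eqref{eq:lower}, \eqref{eq:coerc} and \eqref{eq:AK}, the numbers $\mathsf e$, $\mu\|u\|_2^2$, $M$, $\Theta_1$, $A$ and $K$ are all $\lesssim1$. With \eqref{eq:split1} and Proposition \ref{prop:quarter}, this gives \eqref{eq:large}, the upper bound in \eqref{eq:small}, and the first bound in \eqref{eq:G}.

By \eqref{eq:leib},
\[
\delta_h(\phi_u-\phi^c)=\delta_h(\phi_u-\phi)+\sum_{c'}\chi^{c'}\delta_h(\phi^{c'}-\phi^c)+B^h ,
\]
and there is an analogous formula for $\delta_h(u-v^c)$. Lemma \ref{lem:gauss}(i) and (ii) therefore give, for all $h$,
\begin{equation}\label{eq:local}
\Big\|\max_{|c-u_1|\le3}|\delta_h(u-v^c)|\Big\|_2\lesssim|h|,\qquad
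\Big\|\max_{|c-u_1|\le3}|\delta_h(\phi_u-\phi^c)|\Big\|_2\lesssim|h|^{\frac12}.
\end{equation}

\step1{The lower bound in \eqref{eq:small}} Let $2/N\le h\le\frac1{20}$ and $m:=\min_{|c-u_1|\le3}|\delta_hv^c|$. We regard $\av\cdot$ as a probability measure, and let $\eps\in(0,1)$. If $m\le\eps h^{3/4}$, then either $|u_1-U|>\eps^{-1/2}$, or $|\delta_hv^c|\le\eps h^{3/4}$ for some $c$ with $|c-U|\le3+\eps^{-1/2}$. The first event has probability $\lesssim\eps^{1/2}$ by Markov's inequality. So does the second, because each $\delta_hv^c$ is Gaussian, independent of $U$, and has variance $\gtrsim h^{3/2}$. Taking $\eps$ small gives $\|m\|_2\gtrsim h^{3/4}$. By \eqref{eq:local}, $\|\delta_hu\|_2\ge\|m\|_2-Ch\gtrsim h^{3/4}$ if $h\le h_0$ and $h_0$ is small.

\step2{The singular product} The operators $(1+\partial_1)^{-1}$ and $\partial_1(1+\partial_1)^{-1}$ are bounded on $L^1$, uniformly in $L$. So it suffices to write $\Delta_\rho\phi_u\,\partial_1u=g+\partial_1g'$ with $\|g\|_1+\|g'\|_1\lesssim\rho^{1/8}$. With $d^c:=\chi^c\Delta_\rho(\phi_u-\phi^c)$, we have
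\[
\Delta_\rho\phi_u\,\partial_1u=\Delta_\rho\phi_u\,(\partial_1u-a)+\sum_c\chi^c\Delta_\rho\phi^c\,\partial_1v^c+\sum_cd^c\,\partial_1v^c .
\]
The first term has $\|\cdot\|_1$-norm $\lesssim\rho^{1/4}$. By Lemma \ref{lem:gauss}(iii), the second is $\sum_c\big((\chi^c-\partial_1\chi^c)Z^c+\partial_1(\chi^cZ^c)\big)$ with $Z^c=\OO(\rho^{1/8})$. This has the required form.

For the third term, \eqref{eq:local} and $\|\partial_1u_1\|_p\lesssim1$ give $\|\sum_c(|d^c|+\rho|\partial_1d^c|)\|_{5/4}\lesssim\rho^{1/2}$. We write
\[
d^c\,\partial_1v^c=d^c\,\partial_1v^c_\rho-\partial_1d^c\,(v^c-v^c_\rho)+\partial_1\big(d^c(v^c-v^c_\rho)\big).
\]
Here $\partial_1v^c_\rho=\OO(\rho^{-1/4})$ and $v^c-v^c_\rho=\OO(\rho^{3/4})$. By Lemma \ref{lem:decouple}(iii), the sum over $c$ has the required form, with bound $\rho^{1/4}$.\qed

\section{The infinite-volume limit}\label{sec:plane}

In this section $\langle\cdot\rangle$ is the unconditioned expectation, which includes the average over $z$ and $\vartheta$. We fix a minimizer $u$ and one of the two cases of Theorem \ref{thm:plane}. For a field $g$ on $\Lambda$ we write $g^*:=g(z+S_c\,\cdot)$, and we put $u^\circ:=u^*-c$. Then $\eta_{u^\circ}=(\eta_u)^*$. Let $\square_R:=(-R,R)^2$.

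\subsection{Estimates in the moving frame}

\begin{lemma}\label{lem:transfer}
Let $R\ge1$ and $L\ge2R$.
\begin{enumerate}[label=(\roman*)]
\item Every random field $g\ge0$ satisfies $\big\langle\min\{1,\int_{\square_R}g^*\}\big\rangle\lesssim_R\|g\|_1^{1/3}$.
\item If a Borel set $O\subset H^{-2}(\square_R)$ has white noise measure at most $\beta<1$, then $\xi^*|_{\square_R}\in O$ has probability $\lesssim_R(\log\frac1\beta)^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are immediate for $c=0$, so let $c=u(z)+\vartheta$. Theorem \ref{thm:uniform} and \eqref{eq:G} give $\Theta_1\lesssim1$. Lemma \ref{lem:decouple}(i) then provides $\lab$ and $U$ with $\operatorname{Ent}(\lab)\lesssim|\Lambda|$ and $\|u-U\|_1\lesssim1$. Write the quantity to be estimated as $\langle\Phi(z,c)\rangle$ with $0\le\Phi\le1$. Constants may depend on $R$.

\step1{Disjoint boxes} Take a rectangular grid in $\Lambda$ with spacings $d_1,d_2\in[2R,4R]$, shifted by an independent uniform vector. Fix $j\in\RR$, and attach to each grid point $x$ the box $x+S_{U(x)+j}\square_R$. Boxes in different rows are disjoint. The number of boxes that meet the box of $x$, including itself, is at most
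\[
n(x):=\#\{h\in d_1\ZZ:\ |h|\le2R+R|\delta_hU(x)|\}.
\]
If $|h|\ge4R$ is counted here, then one of $|\delta_hu|(x)$, $|u-U|(x)$ and $|u-U|(x+he_1)$ is at least $|h|/(6R)$. Summing the probabilities over $h$, with $\|\delta_hu\|_2\lesssim|h|^{3/8}$ and $\|u-U\|_1\lesssim1$, gives $\|n\|_1\lesssim1$.

Order the grid points at random. Let $\mathcal Z$ be the set of points that precede all other points whose boxes meet theirs. The boxes of $\mathcal Z$ are disjoint, and a grid point $x$ belongs to $\mathcal Z$ with conditional probability at least $1/n(x)$. Therefore
\[
\av{\Phi(\cdot,U+j)/n}\lesssim|\Lambda|^{-1}\langle\Sigma\rangle,\qquad\Sigma:=\sum_{x\in\mathcal Z}\Phi(x,U(x)+j).
\]
Let $\kappa\ge2$. Outside an event of probability $\lesssim1/\kappa$, we have $n(z)\le\kappa$ and $|u-U|(z)\le\kappa-1$. In that case $\int_0^1\Phi(z,u(z)+\vartheta)\dd\vartheta\le\frac\kappa{n(z)}\int_{-\kappa}^\kappa\Phi(z,U(z)+j)\dd j$. So with $\alpha:=\sup_j|\Lambda|^{-1}\langle\Sigma\rangle$ we obtain $\langle\Phi(z,c)\rangle\lesssim\kappa^{-1}+\kappa^2\alpha$. Since $\Phi\le1$, optimizing in $\kappa$ gives $\langle\Phi(z,c)\rangle\lesssim\alpha^{1/3}$.

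\step2{Estimate of $\alpha$} In (i), disjointness gives $\Sigma\le\int_\Lambda g$, so $\alpha\le\|g\|_1$.

In (ii), fix the grid, the ordering, and a value $l$ of $\lab$ of probability $\pi_l$. The boxes are then deterministic. Under the law of white noise, the number of them on which the sheared noise lies in $O$ is binomial, with at most $|\Lambda|$ trials and parameter at most $\beta$. By Jensen's inequality,
\[
\pi_l\exp\big(t\langle\Sigma\,|\,\lab=l\rangle\big)\le\exp(|\Lambda|\beta e^t)\qquad\text{for }t>0 .
\]
We take $t=\log\frac1\beta$, take logarithms and average. This gives $t\langle\Sigma\rangle\le\operatorname{Ent}(\lab)+|\Lambda|$, so $\alpha\lesssim1/t$.
\end{proof}

Applying (i) to multiples of $g$ shows the following. If $\|g\|_1$ is bounded, then $\int_{\square_R}g^*$ is tight. If $\|g\|_1\to0$, then it tends to zero in probability.

\subsection{Proof of Theorem \ref{thm:plane}}\hfill

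\step1{The equation on the torus} For a simple field, summing \eqref{eq:Gid} over dyadic $\rho'\le\rho$ gives
\begin{equation}\label{eq:prod}
\begin{aligned}
H-H^{(\rho)}&=H_{1/\rho}+\partial_1\psi, \qquad\text{where }\psi:=\phi_u-(\phi_u)_\rho,\\
uH-uH^{(\rho)}&=uH_{1/\rho}+\partial_1(u\psi)-(1+\partial_1)\sum_{\rho'\le\rho}G^{(\rho')}.
\end{aligned}
\end{equation}
By \eqref{eq:moll} and \eqref{eq:G}, both the minimizer and the fields $u^{(N)}$ of Lemma \ref{lem:approx} satisfy
\begin{equation}\label{eq:tails}
\|H_{1/\rho}\|_2+\|\psi\|_2+\sum_{\rho'\le\rho}\|G^{(\rho')}\|_1\lesssim\rho^{\frac18},\qquad\|H^{(\rho)}\|_2\lesssim_\rho1 .
\end{equation}
So for the minimizer, $uH:=\lim_\rho uH^{(\rho)}$ exists in probability in $H^{-3}(\Lambda)$ and satisfies \eqref{eq:prod}. Since \eqref{eq:tails} is uniform in $N$, we also have $u^{(N)}\partial_1\phi_{u^{(N)}}\to uH$ in probability in $H^{-3}(\Lambda)$.

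Let $\tau\in\partial_1C^\infty(\Lambda)$. The function $t\mapsto E_N(u^{(N)}+t\tau)-E_N(u^{(N)})$ is a quartic polynomial. By Lemma \ref{lem:approx}, its infimum tends to zero. Its terms of degree at least two converge to the left-hand side of \eqref{eq:min}, taken on $\Lambda$ and with $t\tau$ in place of $\tau$. Hence its linear coefficient tends to zero, and the limiting polynomial is nonnegative. This proves \eqref{eq:EL} and \eqref{eq:min} on the torus. These two relations and \eqref{eq:prod} keep their form when $u$ is replaced by $u^\circ$ and every other field $g$ by $g^*$.

\step2{Tightness} Lemma \ref{lem:transfer}(ii), applied to complements of compact sets, shows that $\xi^*$ is tight.

We next show that $\|u^\circ\|_{L^2(\square_R)}$ is tight. In case (i) this follows from $\mu\|u\|_2^2\lesssim1$. In case (ii), the function $y:=(u_1)^*-c$ solves $\partial_2y=(f^{(1)})^*+y\,(\partial_1u_1)^*$. Gronwall's lemma gives $\sup_{|x_2|<R}|y(x_1,x_2)|\le J(x_1)e^{J(x_1)}$ for almost every $x_1$, where
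\[
J(x_1):=|y(x_1,0)|+\int_{-R}^R\big(|f^{(1)}|+|\partial_1u_1|\big)^*\dd x_2 .
\]
For $x_1\in[0,1]$ we have $\langle|y(x_1,0)|\rangle\le1+\|u_1(\cdot+x_1e_1)-u\|_1\lesssim1$. By Lemma \ref{lem:transfer}(i), $\int_0^1J$ is tight. So $y$ has a tight bound on some segment $\{x_1\}\times(-R,R)$. The norms of $\partial_1y=(\partial_1u_1)^*$ and $u^\circ-y=(u-u_1)^*$ in $L^2(\square_R)$ are also tight, and the claim follows.

For $\beta>\frac32$, Theorem \ref{thm:uniform} shows that
\[
g:=\int_\RR|\delta_hu|^2\big((1+|h|)^{-\beta}+|h|^{-\frac94}\big)\dd h
\]
satisfies $\|g\|_1\lesssim_\beta1$. Therefore all seminorms of $u^\circ$ in $\mathcal X$ are tight, and so are its local norms in $L^2_{x_2}H^{5/8}_{x_1}$. Moreover,
\[
\partial_2u^\circ=\tfrac12\partial_1(u^\circ)^2+((\eta_u)_1)^*-\partial_1\big(R_1(\phi_u-(\phi_u)_1)\big)^*
\]
has tight local norms in $L^1_{x_2}H^{-2}_{x_1}$. The Aubin--Lions--Simon lemma gives tightness in $L^2_{loc}$. Since $\beta>\frac32$ is arbitrary, $u^\circ$ is tight in $\mathcal X$.

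\step3{Passage to the limit} Consider a sequence $L\to\infty$ along which the laws converge. We pass to a subsequence and use Skorokhod's representation. We may then assume that almost surely $(\xi^*,u^\circ)$ converges to a limit $(\xi^\infty,u^\infty)$. By including countably many tight real variables in the representation, we may also assume that the local norms of $u^\circ$ in $L^2_{x_2}H^{5/8}_{x_1}$, and of each $(H^{(\rho)})^*$ in $L^2$, stay bounded.

The map $u\mapsto H^{(\rho)}$ is continuous from $\mathcal X$ to the distributions. So for fixed $\rho$, the field $(H^{(\rho)})^*$ converges weakly in $L^2_{loc}$ to the corresponding field of $u^\infty$. Both this field and its product with $u^\circ$ therefore converge in $H^{-3}_{loc}$. By \eqref{eq:prod}, \eqref{eq:tails} and Lemma \ref{lem:transfer}(i), the limits $\rho\downarrow0$ hold in probability in $H^{-3}_{loc}$, uniformly in $L$. Hence they exist for $u^\infty$ and can be exchanged with $L\to\infty$. This proves the first condition of Definition \ref{def:gs} and \eqref{eq:EL}.

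For \eqref{eq:min}, let $\tau=\partial_1\tau'$ with $\tau'\in C_c^\infty$. The last term is $\int(|\partial_1|^{1/2}g)^2$ with $g:=\partial_2\tau'-u^\circ\tau-\frac12\tau^2$. The function $g$ has a fixed compact support, and by interpolation it converges in $L^2_{x_2}H^{1/2}_{x_1}$. By \eqref{eq:half}, the values of this term on the torus and on the plane differ by $O(L^{-2})$. So \eqref{eq:min} passes to the limit.

In case (i), the laws are stationary and $\xi^*$ is white noise on every fixed square once $L$ is large. The bounds \eqref{eq:small}--\eqref{eq:large} pass to the limit as in the proof of Theorem \ref{thm:uniform}. In case (ii), Lemma \ref{lem:transfer}(ii) passes to the limit for open sets $O$. A null set of white noise is contained in open sets of arbitrarily small measure, so it is a null set for the limit.\qed

\end{document}
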